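# A Bott periodicity theorem for spaces of measures and the kernel of the coarse assembly map

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a discrete metric space $X$ with bounded geometry, let $M_R(X)$ be the space of probability measures for which every 1-Lipschitz map from $X$ to Hilbert space has variance at most $R^2$. It contains the Rips complex $P_R(X)$. We extend the coarse assembly map to $\lim_{R\to\infty}K_*(M_R(X))$, and use a Bott periodicity theorem for spaces of measures to show that the extension is always injective. This determines the kernel of the coarse assembly map for every space with bounded geometry. We also construct one space for which the $\ell^p$ coarse Novikov conjecture fails for all $1<p<\infty$.

**Contents**

1. Introduction
2. The coarse assembly map and concentrated measures
3. A Bott periodicity theorem for spaces of measures
4. The Bott map for sparse sets
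5. Reduction to sparse sets and proof of the main theorem
6. The $\ell^p$ coarse Novikov conjecture

## 1. Introduction

For a discrete metric space $X$ with bounded geometry, higher indices define the coarse assembly map
$$\mu:\lim_{d\to\infty}K_*(P_d(X))\to K_*(C^*(X)).$$
The coarse Novikov conjecture predicts that $\mu$ is injective. This holds when $X$ coarsely embeds into Hilbert space [22] or into a Banach space with Property (H) [3]. L. Guo, Z. Luo, Q. Wang and Y. Zhang [7] proved it when $X$ has a fibred coarse embedding into an $\ell^p$-space. Recent preprints of OpenAI [14, 15] show that the conjecture and its maximal version fail in general. This leaves the problem of deciding, for an arbitrary $X$, which classes have vanishing index.

We solve this problem. Let $M_R(X)$ be the space of probability measures $\nu$ on $X$ such that
$$\operatorname{Var}_\nu(F):=\tfrac12\sum_{x,y}\nu(x)\nu(y)\|F(x)-F(y)\|^2\le R^2$$
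for every 1-Lipschitz map $F:X\to\ell^2$. We call these measures *concentrated*. Points of the Rips complex $P_R(X)$ are concentrated. So are the uniform measures on the members of an expander family, with one value of $R$.

**Theorem 1.1** [Theorem 2.6]. *Let $X$ be any discrete metric space with bounded geometry. The coarse assembly map factors as*
$$\lim_{d\to\infty}K_*(P_d(X))\xrightarrow{\ i_*\ }\lim_{R\to\infty}K_*(M_R(X))\xrightarrow{\ \alpha\ }K_*(C^*(X)),$$
*where $i$ is the inclusion and $\alpha$ is injective.*

**Corollary 1.2.** *A class in $K_*(P_d(X))$ has vanishing higher index if and only if it vanishes in $K_*(M_R(X))$ for some $R\ge d$. In particular, $X$ satisfies the coarse Novikov conjecture if and only if $i_*$ is injective.*

The criterion is integral, and involves only the $K$-homology of locally compact spaces.

There is also an assembly map $\mu_p$ with values in the $K$-theory of the $\ell^p$ Roe algebra $B^p(X)$ [5, 23]. Its injectivity is the $\ell^p$ coarse Novikov conjecture. This is known for spaces of finite asymptotic dimension [23], for subspaces of Hadamard manifolds [18], and for spaces which coarsely embed into some $\ell^q$ [21]. Y. C. Chung and P. Nowak [5] showed that $\mu_p$ need not be surjective. To our knowledge, injectivity has remained open for $p\ne2$. Corollary 1.2 suggests a way to disprove it: fill long circles by discs of concentrated measures.

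**Theorem 1.3** [Theorem 6.3]. *There is a coarse disjoint union $X$ of finite graphs of uniformly bounded degree, and a class of infinite order in $\lim_dK_1(P_d(X))$, which lies in the kernel of $\mu_p$ for every $1<p<\infty$.*

For $p=2$ the existence of such a space is the result of [14]. We do not use that result.

The proof of Theorem 1.1 has three steps.

The first step constructs $\alpha$. The Mazur map $\nu\mapsto\sqrt\nu$ turns a measure into a rank one projection, and we show that concentrated measures give projections which are uniformly approximable by operators of finite propagation. For expanders these are the projections behind the counterexamples in [10]. Rank one projections attached to measured asymptotic expanders were studied by K. Li, J. Špakula and J. Zhang [13].

The second step constructs a Bott map in the opposite direction. Its idea comes from [7], which builds on work of G. Kasparov and G. Yu [12]. There a displacement $x-x_0$ in $\ell^p$ is carried into Hilbert space by the Mazur map before Clifford multiplication is applied. The resulting nonlinear symbol is uniformly continuous in $x_0$, and is identified by finite-dimensional Bott periodicity. A single map of this kind cannot exist for a Banach space containing expanders [2, 4].

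We instead take the displacement $z-\delta_x$ in an affine space of measures, and carry it into Hilbert space by a map which depends on $z$. A minimax argument, of the kind used by R. Tessera [20] and M. Ostrovskii [16] to characterize coarse embeddability, provides such a map whenever $z$ is far from the concentrated measures. The index of the symbol is therefore supported near $M_R(X)$. This gives a left inverse of $\alpha$ on unions of annuli which move apart at infinity.

The third step passes to all of $X$. As observed in [7], injectivity does not pass through a Mayer–Vietoris sequence. It does pass when the pieces have compatible left inverses, and our Bott maps are compatible.

Section 2 defines $\alpha$. Section 3 proves the Bott periodicity theorem for finite subsets of $X$, and Section 4 applies it to unions of annuli. Section 5 completes the proof of Theorem 1.1. Section 6, which can be read independently, proves Theorem 1.3.

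## 2. The coarse assembly map and concentrated measures

Throughout, $X$ is a discrete metric space such that $N(r)=\sup_x\#\{y\mid d(x,y)\le r\}$ is finite for all $r$. Fix $o\in X$ and put $\rho(x)=d(o,x)$. The coefficient algebras $A$ and $D$ are separable $C^*$-algebras, $\mathcal K$ denotes the compact operators, and $SA=C_0((0,1),A)$. We use the standard properties of $KK$-theory from [1].

### 2.1. Roe algebras with coefficients

For a nonempty closed set $I\subseteq[0,\infty)$ and $s\geq1$, let $I^s=\{t\ge0\mid d(t,I)\le s\}$.

**Definition 2.1.** Consider the $X\times X$ matrices $T$ with uniformly bounded entries in $A\otimes\mathcal K$ for which there are $r,s$ such that

1. $T(x,y)=0$ if $d(x,y)>r$, that is, $T$ has propagation at most $r$;
2. $T(x,y)=0$ unless $\rho(x),\rho(y)\in I^s$.

Their closure in the operator norm on $\ell^2(X)\otimes(A\otimes\mathcal K)$ is denoted by $C^*_I(X;A)$. We omit $I$ when $I=[0,\infty)$.

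Thus $C^*(X;\mathbb C)=C^*(X)$, and $C_I^*(X;A)$ is an ideal of $C^*(X;A)$. For a matrix of propagation at most $r$, the Schur test gives
$$\|T\|\le N(r)\sup_{x,y}\|T(x,y)\|.\tag{2.1}$$

**Lemma 2.2.** *The functors $A\mapsto K_j(C^*_I(X;A))$ factor through $KK$, which gives products*
$$K_j(C_I^*(X;A))\times KK(A,D)\to K_j(C_I^*(X;D)),\qquad(a,y)\mapsto a\otimes y.$$
*A transformation between functors on $KK$ which is natural for $*$-homomorphisms commutes with these products. There is a natural isomorphism*
$$\kappa:K_0(C_I^*(X;A))\to K_1(C_I^*(X;SA)),\qquad\kappa[P]=[\exp(2\pi itP)].$$

*Proof.* A completely positive contraction, applied to the entries, is contractive for the operator norm. Hence $C_I^*(X;\cdot)$ preserves extensions with a completely positive contractive section, and in particular split extensions. After an identification $\mathcal K\otimes\mathcal K\cong\mathcal K$, a corner embedding $A\to A\otimes\mathcal K$ induces conjugation by an isometry in the multiplier algebra. So the functors are split exact and stable.

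By theorems of N. Higson, every stable split exact functor from separable $C^*$-algebras to abelian groups is homotopy invariant [9] and factors through $KK$ [8]. Every $KK$-class is a composition of $*$-homomorphisms and inverses of $*$-homomorphisms which are $KK$-equivalences [6]. This proves the second assertion. Finally, $\kappa$ is the exponential map induced by $0\to SA\to C_0((0,1],A)\to A\to0$, whose middle term is contractible. ∎

### 2.2. Concentrated measures

We give $M_R=M_R(X)$ the $\ell^1$ topology. For $\nu\in M_R$ put $m(\nu)=\sum_x\nu(x)\rho(x)$. Since $\rho$ is 1-Lipschitz, $m(\nu)$ is finite and
$$\sum_x\nu(x)|\rho(x)-m(\nu)|^2\le R^2.\tag{2.2}$$

**Lemma 2.3.** *The map $m:M_R\to[0,\infty)$ is continuous and proper. In particular, $M_R$ is locally compact and second countable.*

*Proof.* The set $M_R$ is closed in $\ell^1(X)$ by Fatou's lemma. A convergent sequence in $M_R$ is tight, so its means are bounded by (2.2). Its second moments are then bounded too, and the means converge by uniform integrability. By (2.2) again, the closed set $m^{-1}[0,t]$ is tight, hence compact. ∎

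The Rips complex $P_R(X)$, which consists of the probability measures whose support has diameter at most $R$, is a closed subspace of $M_R$. Let $\pi_\nu$ be the projection of $\ell^2(X)$ onto the line spanned by $\sqrt\nu$.

**Proposition 2.4.** *If $\nu\in M_R$ and $r>0$, the distance from $\pi_\nu$ to the operators of propagation at most $r$ is at most $2R/r$.*

*Proof.* The compressions of $\pi_\nu$ to finite sets $Y\subseteq X$ converge to $\pi_\nu$ in norm, so it suffices to treat them. By the Hahn–Banach theorem, we must show that
$$\Big|\sum_{x,y}\sqrt{\nu(x)\nu(y)}\,k(x,y)\Big|\le 2R/r$$
for every $Y\times Y$ matrix $k$ of trace norm at most one with $k(x,y)=0$ whenever $d(x,y)\le r$.

Write $k(x,y)=\langle a(x),b(y)\rangle$, where $a,b$ take values in a finite-dimensional Hilbert space, vanish off $Y$, and satisfy $\sum\|a(x)\|^2\le1$ and $\sum\|b(x)\|^2\le1$. The sum above is $\langle u,v\rangle$, where
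$$u=\sum_x\sqrt{\nu(x)}\,a(x),\qquad v=\sum_x\sqrt{\nu(x)}\,b(x).$$
Both vectors have norm at most one.

For $x\in X$, let $Q_{x,t}$ be the projection onto the span of $\{b(y)\mid d(x,y)\le t\}$. Put
$$Q_x=\frac1r\int_0^rQ_{x,t}\,dt,\qquad Q=\sum_x\nu(x)Q_x.$$
Then $Q_xa(x)=0$ and $Q_xb(x)=b(x)$. From $Q_{x,t}\le Q_{y,t+d(x,y)}$ we get $\|Q_x-Q_y\|\le d(x,y)/r$. So for a unit vector $w$, the map $x\mapsto rQ_xw$ is 1-Lipschitz, and
$$\sum_x\nu(x)\|(Q_x-Q)w\|^2\le R^2/r^2.$$
The Cauchy–Schwarz inequality gives
$$|\langle Qu,w\rangle|=\Big|\sum_x\sqrt{\nu(x)}\,\langle a(x),(Q-Q_x)w\rangle\Big|\le R/r.$$
Thus $\|Qu\|\le R/r$, and in the same way $\|(1-Q)v\|\le R/r$. Since $\langle u,v\rangle=\langle Qu,v\rangle+\langle u,(1-Q)v\rangle$, the estimate follows. ∎

Write $M_R[I]=m^{-1}(I)$. We regard scalar entries as entries in $\mathcal K$ by means of a fixed rank one projection.

**Corollary 2.5.** *The family $\Pi=(\pi_\nu)_\nu$ is a projection in $C_I^*(X;C_0(M_R[I^s]))$.*

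*Proof.* The map $\nu\mapsto\pi_\nu$ is norm continuous. Proposition 2.4 and a partition of unity give a continuous family $T_\nu$ of propagation at most $r$ with $\|T_\nu-\pi_\nu\|\le3R/r$.

Choose a continuous $f:\mathbb R\to[0,1]$ which equals one on $[-r,r]$ and vanishes off $[-2r,2r]$. Let $f_\nu$ be multiplication by $f(\rho-m(\nu))$. By (2.2), $\|\pi_\nu-f_\nu\pi_\nu f_\nu\|\le2R/r$. Hence $f_\nu T_\nu f_\nu$ is within $5R/r$ of $\pi_\nu$. Its entries are compactly supported continuous functions of $\nu\in M_R[I^s]$, and it is supported over $I^{s+2r}$. Now let $r\to\infty$. ∎

### 2.3. The assembly map for concentrated measures

Define
$$E_I(D)=\lim_{R,s\to\infty}KK(C_0(M_R[I^s]),D),$$
$$\alpha_I:E_I(D)\to K_0(C_I^*(X;D)),\qquad\alpha_I(y)=[\Pi]\otimes y.$$
These maps are well defined and commute with inclusions of the sets $I$, since the projections $\Pi$ are restrictions of one another. Taking $I=[0,\infty)$ and $D=\mathbb C$ or $S\mathbb C$, we obtain
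$$\alpha:\lim_{R\to\infty}K_*(M_R(X))\to K_*(C^*(X)).$$

On a Rips complex, $\Pi$ is the cut-off projection, and $y\mapsto[\Pi]\otimes y$ is a standard description of the assembly map (cf. [19]). Concretely, let $(H,F)$ be a cycle over $P_d(X)$, and let $\phi_x$ be the barycentric coordinates. The isometry $h\mapsto(\phi_x^{1/2}h)_x$ identifies $H$ with the range of $\Pi$. It identifies $\Pi(1\otimes F)\Pi$ with $\sum_x\phi_x^{1/2}F\phi_x^{1/2}$, which is the operator whose index defines $\mu$. So $\mu=\alpha\circ i_*$, and Theorem 1.1 follows from the next statement.

**Theorem 2.6.** *For every separable $C^*$-algebra $D$, the map $\alpha:E_{[0,\infty)}(D)\to K_0(C^*(X;D))$ is injective.*

## 3. A Bott periodicity theorem for spaces of measures

In this section $Y\subseteq X$ is finite and nonempty, and $M_R^Y=M_R\cap\operatorname{Prob}(Y)$. The letter $F$ always denotes a 1-Lipschitz map from all of $X$ to the complex Hilbert space $\ell^2$.

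### 3.1. Hilbert norms on a space of measures

Let $V(Y)$ be the affine space of functions $z:Y\to\mathbb C$ with sum one. Let $V_0(Y)$ be the space of functions with sum zero, with the inner product of $\ell^2(Y)$. Each $F$ defines a Hermitian form
$$q_F(v)=\Big\|\sum_xv(x)F(x)\Big\|^2,\qquad v\in V_0(Y).$$
The set $\mathcal Q$ of these forms is bounded, and it is convex because we can take weighted direct sums of maps. It contains a positive definite form $q_0$: take $F(x)=\varepsilon\delta_x$ on $Y$ and $F=0$ elsewhere, with $\varepsilon$ small.

For $z\in V(Y)$ and $\nu\in\operatorname{Prob}(Y)$ put
$$\Phi(z,\nu)=\sup_F\sum_x\nu(x)q_F(z-\delta_x)=\sup_F\big(\operatorname{Var}_\nu(F)+q_F(z-\nu)\big).\tag{3.1}$$
This function is continuous, and convex in $\nu$. The set
$$U_R(Y)=\{z\in V(Y)\mid\Phi(z,\nu)<R^2\text{ for some }\nu\in\operatorname{Prob}(Y)\}$$
is open. It is bounded since $q_0$ is positive definite.

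A *selection* on an open set $U\subseteq U_R(Y)$ is a continuous map $\sigma:U\to\operatorname{Prob}(Y)$ with $\Phi(z,\sigma(z))<R^2$. Selections exist by a partition of unity, and they form a convex set. By (3.1), they take values in $M_R^Y$.

**Definition 3.1.** Let $Y\subseteq Y'$ be finite and let $U\subseteq V(Y')$ be open. A *$(Y,R,U)$-family* is a continuous family $(q_z)_{z\in V(Y')}$ of positive definite Hermitian forms on $V_0(Y')$ such that

1. $q_z(\delta_x-\delta_y)\le d(x,y)^2$ for all $z$ and all $x,y\in Y$;
2. $q_z(z-\delta_x)\ge R^2/4$ for all $z\notin U$ and all $x\in Y$.

These families form a convex set.

**Lemma 3.2.** *There is a $(Y,R,U_R(Y))$-family on $V(Y)$ with all $q_z\in\mathcal Q$.*

*Proof.* Every form in $\mathcal Q$ satisfies (1). If $z_0\notin U_R(Y)$, the minimax theorem gives
$$\sup_{q\in\mathcal Q}\min_{x\in Y}q(z_0-\delta_x)=\min_{\nu}\Phi(z_0,\nu)\ge R^2.$$
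So some $q\in\mathcal Q$ satisfies $q(z_0-\delta_x)>R^2/4$ for all $x\in Y$. By taking a convex combination with a small weight on $q_0$, we may assume that $q$ is positive definite. The strict inequalities persist on a neighbourhood of $z_0$. These neighbourhoods and $U_R(Y)$ cover $V(Y)$. Use $q_0$ on $U_R(Y)$, and combine the forms by a partition of unity. ∎

Given a $(Y,R,U)$-family, write $q_z(v)=\|H_zv\|^2$ with $H_z$ positive and invertible. For $x\in Y$ put
$$\xi_z(x)=H_z(z-\delta_x),\qquad\eta_z(x)=\frac{\xi_z(x)}{\max\{\|\xi_z(x)\|,R/2\}}.\tag{3.2}$$
The radial projection onto a ball of a Hilbert space is 1-Lipschitz. Hence $\eta_z$ is $(2/R)$-Lipschitz in $x$. Moreover, $\|\eta_z(x)\|=1$ for $z\notin U$.

### 3.2. The Bott map for a finite set

For a finite-dimensional complex Hilbert space $V_0$, let $c(v)=v\wedge+(v\wedge)^*$ act on the graded space $\Lambda^*V_0$. Then $c(v)^2=\|v\|^2$. If $V$ is an affine space over $V_0$ and $z_0\in V$, the symbol $z\mapsto c(z-z_0)$ defines the Bott element of $K_0(C_0(V))$. By Bott periodicity it has an inverse $[V]\in KK(C_0(V),\mathbb C)$. Both classes are multiplicative for products of affine spaces.

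Let $A$ be unital and $r\ge1$. A projection $P$ in the algebra of $Y\times Y$ matrices over $A\otimes\mathcal K$ is *$r$-controlled* if it is within $1/8$ of a matrix of propagation at most $r$. Its range is a finitely generated projective $A$-module. For a map $\eta:Y\to V_0$, let $c(\eta)$ be the diagonal matrix with entries $c(\eta(x))$. We also write $P$ for $P\otimes1_{\Lambda^*V_0}$.

**Lemma 3.3.** *Let $P$ be $r$-controlled and let $R\ge16rN(r)$. If $\eta$ is $(2/R)$-Lipschitz and $1/2\le\|\eta(x)\|^2\le2$ for all $x\in Y$, then $Pc(\eta)P$ is invertible on the range of $P$.*

*Proof.* Let $T$ be the approximating matrix, so that $\|T\|\le9/8$. Applying (2.1) to $[T,c(\eta)]$, we get
$$\|[P,c(\eta)]\|\le\frac{2\sqrt2}{8}+N(r)\cdot\frac98\cdot\frac{2r}{R}<\frac12.$$
Therefore $(Pc(\eta)P)^2=Pc(\eta)^2P-Pc(\eta)(1-P)c(\eta)P\ge P/4$. ∎

Let $U\subseteq V$ be bounded and open. If $(\eta_z)_{z\in\overline U}$ is continuous and $Pc(\eta_z)P$ is invertible for $z\in\partial U$, the difference construction gives a class
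$$\operatorname{ind}(P,\eta)\in K_0(C_0(U)\otimes A).$$
It depends only on the operators on $\partial U$, and is unchanged by homotopies which stay invertible there. It is compatible with enlarging $U$ by points at which the operator is invertible.

For a compact metrizable space $M$ and a continuous map $\sigma:U\to M$, compose
$$C(M)\otimes C_0(U)\to C_0(V),\qquad f\otimes g\mapsto(f\circ\sigma)g,$$
with $[V]$. The Kasparov product with this class over $C_0(U)$ is a map
$$\sigma_!:K_0(C_0(U)\otimes A)\to KK(C(M),A).$$
It depends only on the homotopy class of $\sigma$, and is compatible with inclusions of open sets.

**Definition 3.4.** Let $P$ be $r$-controlled and let $R\ge16rN(r)$. Choose a $(Y,R,U_R(Y))$-family on $V(Y)$, with $\eta$ as in (3.2), and a selection $\sigma$ on $U_R(Y)$. The *Bott map* is
$$\beta_{Y,R}(P)=\sigma_!\operatorname{ind}(P,\eta)\in KK(C(M_R^Y),A).$$

By convexity and Lemma 3.3, this class is independent of both choices. It is additive for direct sums, natural in $A$, and constant along paths of $r$-controlled projections.

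**Proposition 3.5.** *Let $P,Y,R$ be as in Definition 3.4, let $Y'\supseteq Y$ be finite, and let $R'>R$. Then $\beta_{Y',R'}(P)$ is the image of $\beta_{Y,R}(P)$ under the inclusion $M_R^Y\subseteq M_{R'}^{Y'}$.*

*Proof.* Put $U=U_R(Y)$ and $U'=U_{R'}(Y')$. Let $q,\eta,\sigma$ and $q',\eta',\sigma'$ be the data used for the two classes. Let $Z$ be the orthogonal complement of $V_0(Y)$ in $V_0(Y')$, so that $V(Y')=V(Y)\times Z$.

For small $\varepsilon>0$ we have $\Phi(z+w,\sigma(z))<(R')^2$ whenever $z\in U$, $w\in Z$ and $\|w\|<\varepsilon$. Thus
$$U''=U\times\{w\in Z\mid\|w\|<\varepsilon\}$$
is contained in $U'$, and $\sigma''(z+w)=\sigma(z)$ is a selection on $U''$. In particular, $\sigma''$ is homotopic to $\sigma'|_{U''}$ as a map to $M_{R'}^{Y'}$.

The formula
$$q''_{z+w}(v+u)=q_z(v)+\frac{R^2}{4\varepsilon^2}\|u\|^2,\qquad v\in V_0(Y),\ u\in Z,$$
defines a $(Y,R,U'')$-family. Let $\eta''$ be given by (3.2). Both $q'$ and $q''$ are $(Y,R,U')$-families, and $P$ is supported on $Y$. On $\partial U'$ the vectors (3.2) for $q'$ are the same whether we use $R$ or $R'$. The segment from $q'$ to $q''$ and Lemma 3.3 therefore show that $\operatorname{ind}(P,\eta')$ is the image of $\operatorname{ind}(P,\eta'')\in K_0(C_0(U'')\otimes A)$.

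On $\overline{U''}$ put $\zeta_{z+w}(x)=(\eta_z(x),w/\varepsilon)$. This map is $(2/R)$-Lipschitz in $x$. On $\partial U''$ we have
$$\|\eta''\|=1,\qquad1\le\|\zeta\|^2\le2,\qquad\operatorname{Re}\langle\eta'',\zeta\rangle\ge0.$$
So Lemma 3.3 applies along the segment from $\eta''$ to $\zeta$. The class $\operatorname{ind}(P,\zeta)$ is the exterior product of $\operatorname{ind}(P,\eta)$ and the Bott element of $Z$. Since $[V(Y')]=[V(Y)]\times[Z]$, the map $\sigma''_!$ sends it to the image of $\sigma_!\operatorname{ind}(P,\eta)$. ∎

### 3.3. The Bott map of the projection $\Pi$

**Theorem 3.6.** *Let $M=M_{R_0}^Y$, and regard $\Pi$ as a $Y\times Y$ matrix over $C(M)$. Suppose that $\Pi$ is $r$-controlled, $R\ge16rN(r)$ and $R>2R_0$. Then*
$$\beta_{Y,R}(\Pi)\in KK(C(M_R^Y),C(M))$$
*is the class of the restriction homomorphism.*

*Proof.* Put $U=U_R(Y)$. Since $\Phi(\nu,\nu)\le R_0^2$ for $\nu\in M$, we have $M\subseteq U$. Use the family from Lemma 3.2. The section $\sqrt\nu$ trivializes the range of $\Pi$. At $(z,\nu)$ the operator $\Pi c(\eta_z)\Pi$ becomes $c(\bar\eta)$, where
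$$\bar\eta=\sum_x\nu(x)\eta_z(x).$$
Put $\bar\xi=\sum_x\nu(x)\xi_z(x)=H_z(z-\nu)$. As $q_z\in\mathcal Q$ and $\nu\in M$, we have $\sum_x\nu(x)\|\xi_z(x)-\bar\xi\|^2\le R_0^2$. For $z\notin U$ this gives
$$\operatorname{Re}\langle\bar\eta,\bar\xi\rangle\ge\sum_x\nu(x)\big(\|\xi_z(x)\|-\|\xi_z(x)-\bar\xi\|\big)\ge\frac R2-R_0>0.$$
So the segment from $\bar\eta$ to $\bar\xi$ avoids zero on $\partial U\times M$. The segment from $H_z(z-\nu)$ to $z-\nu$ also avoids zero there, because $H_z$ is positive and invertible and $z\ne\nu$. Hence $\operatorname{ind}(\Pi,\eta)$ is the class of the symbol $c(z-\nu)$ on $U\times M$.

For small $\varepsilon$, this class comes from the open subset
$$\{(\nu+v,\nu)\mid\nu\in M,\ v\in V_0(Y),\ \|v\|<\varepsilon\}\subseteq U\times M,$$
on which it is the Bott element in the variable $v$. On this subset, $\sigma(\nu+tv)$ is a homotopy from $\sigma(\nu)$ to $\sigma(\nu+v)$. The family of translations by $\nu$ is homotopic to a constant translation, so the Bott element cancels $[V(Y)]$. It follows that $\beta_{Y,R}(\Pi)$ is the class induced by $\sigma|_M:M\to M_R^Y$.

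Finally, $\Phi(\nu,(1-t)\sigma(\nu)+t\nu)<R^2$ by convexity. So $\sigma|_M$ is homotopic to the inclusion inside $M_R^Y$. ∎

## 4. The Bott map for sparse sets

Call $I\subseteq[0,\infty)$ *sparse* if, for every $s$, all connected components of $I^s$ are bounded. Their nonempty preimages under $\rho$ are finite annuli $Y_{s,n}\subseteq X$. Put
$$M'_{R,s}=\bigsqcup_nM_R^{Y_{s,n}}.$$
This is a closed subspace of $M_R[I^s]$.

**Lemma 4.1.** *If $I$ is sparse, these inclusions induce an isomorphism*
$$\lim_{R,s\to\infty}\prod_nKK(C(M_R^{Y_{s,n}}),D)=\lim_{R,s\to\infty}KK(C_0(M'_{R,s}),D)\cong E_I(D).$$

*Proof.* The equality is countable additivity of $KK$ in the first variable. For $\nu\in M_R[I^s]$ put
$$\psi_\nu(x)=\max\Big\{0,\,1-\frac{|\rho(x)-m(\nu)|}{2R}\Big\}.$$
By (2.2), the measure $\psi_\nu\nu$ has mass at least $1/2$. Its normalization $\nu'$ is supported in a single annulus $Y_{s+2R,n}$.

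The measures $\nu_t=(1-t)\nu+t\nu'$ satisfy $\nu_t\le2\nu$, so all their variances are at most $2R^2$. Also $|m(\nu_t)-m(\nu)|\le2R$. Thus $\nu_t$ is a proper homotopy in $M_{2R}[I^{s+2R}]$ from the inclusion to a map into $M'_{2R,s+2R}$. It does not enlarge supports, so it keeps $M'_{R,s}$ inside $M'_{2R,s+2R}$. Hence $\nu\mapsto\nu'$ induces the inverse map on the limits. ∎

**Theorem 4.2.** *For every sparse $I$ there is a homomorphism*
$$\beta_I:K_0(C_I^*(X;D))\to E_I(D)$$
*with $\beta_I\circ\alpha_I=\mathrm{id}$. These homomorphisms commute with the maps induced by inclusions of sparse sets.*

*Proof.* First let $D$ be unital. Let $\mathcal C_s\subseteq C_I^*(X;D)$ be the closure of the matrices of finite propagation supported in $\bigsqcup_nY_{s,n}\times Y_{s,n}$. A matrix of propagation at most $r$ supported over $I^s$ belongs to $\mathcal C_{s+r}$. So $C_I^*(X;D)$ is the inductive limit of the algebras $\mathcal C_s$.

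Choosing a finite rank projection in $\mathcal K$ for each $n$ gives an approximate unit of projections in $\mathcal C_s$. Thus $K_0(\mathcal C_s)$ is the Grothendieck group of homotopy classes of projections in matrix algebras over $\mathcal C_s$. We absorb the matrix factor into $\mathcal K$.

For a projection $P=(P_n)$ in $\mathcal C_s$, all blocks $P_n$ are $r$-controlled for one $r$. By compactness, one $r$ also suffices along a path of projections. For $R\ge16rN(r)$ define
$$\beta_I[P]=\big(\beta_{Y_{s,n},R}(P_n)\big)_n\in E_I(D),$$
using Lemma 4.1. This is additive and homotopy invariant.

When $s$ increases, or $I$ is replaced by a larger sparse set, each new annulus contains finitely many of the old ones. The new block of $P$ is the direct sum of the corresponding old blocks. Proposition 3.5 therefore shows that $\beta_I$ is independent of $R$ and $s$ and commutes with inclusions. The construction is natural in $D$. By adjoining units and using split exactness, it extends to a natural transformation on all separable $D$.

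Now represent $y\in E_I(D)$ by a class in $KK(A,D)$, where $A=C_0(M'_{R_0,s})$. The projection $\Pi\in C_I^*(X;A)$ is block diagonal, and its blocks are those of Theorem 3.6. By Corollary 2.5, they are $r$-controlled for one $r$. So for large $R$, the class $\beta_I[\Pi]$ is represented by the restriction homomorphism $C_0(M'_{R,s})\to A$. Lemma 2.2 gives
$$\beta_I\alpha_I(y)=\beta_I([\Pi]\otimes y)=\beta_I[\Pi]\otimes y=y.\qquad∎$$

## 5. Reduction to sparse sets and proof of the main theorem

Consider the sparse sets
$$I_0=\bigcup_{n\ge0}[(2n)^2,(2n+1)^2],\qquad I_1=\bigcup_{n\ge0}[(2n+1)^2,(2n+2)^2],\qquad L=I_0\cap I_1.$$
We have $I_0\cup I_1=[0,\infty)$ and $I_0^s\cap I_1^s=L^s$. As in [11], the ideals $C^*_{I_0}$ and $C^*_{I_1}$ therefore have sum $C^*(X;D)$ and intersection $C^*_L$. This gives an exact sequence, natural in $D$,
$$K_0(C_L^*)\to K_0(C_{I_0}^*)\oplus K_0(C_{I_1}^*)\to K_0(C^*(X;D))\xrightarrow{\ \partial\ }K_1(C_L^*).\tag{5.1}$$
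Put $\chi(t)=\min\{1,d(t,I_0)\}$. For a projection $P$, the element $P\chi(\rho)P$ belongs to $C^*_{I_1}$ and equals $P$ modulo $C^*_{I_0}$. Hence
$$\partial[P]=[\exp(2\pi iP\chi(\rho)P)].\tag{5.2}$$

Define $\varphi:SC_0(M_R[L^s])\to C_0(M_R)$ by $\varphi(f)(\nu)=f(\chi(m(\nu)),\nu)$ when $0<\chi(m(\nu))<1$, and by zero otherwise.

**Lemma 5.1.** *If $y\in KK(C_0(M_R),D)$ and $\varphi^*y=0$, then $y$ is the sum of classes coming from $M_R[I_0^s]$ and $M_R[I_1^s]$.*

*Proof.* Consider the double mapping cylinder
$$\mathrm{Cyl}=(\{0\}\times M_R[I_0^s])\cup([0,1]\times M_R[L^s])\cup(\{1\}\times M_R[I_1^s]).$$
The proper projection $\mathrm{Cyl}\to M_R$ has the section $j(\nu)=(\chi(m(\nu)),\nu)$. The restriction of $j_*y$ to the open set $(0,1)\times M_R[L^s]$ is $\varphi^*y=0$. By exactness, $j_*y$ comes from the two ends. Now project back to $M_R$. ∎

**Lemma 5.2.** *Let $\Pi_L$ be the restriction of $\Pi$ to $M_R[L^s]$. Then $\partial[\Pi]=\varphi_*\kappa[\Pi_L]$ in $K_1(C_L^*(X;C_0(M_R)))$.*

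*Proof.* Since $\pi_\nu$ has rank one, $\Pi\chi(\rho)\Pi=g\Pi$, where $g(\nu)=\sum_x\nu(x)\chi(\rho(x))$. The function $\chi$ is locally constant off $L^1$. By (2.2), $g(\nu)-\chi(m(\nu))$ therefore tends to zero uniformly as $d(m(\nu),L)\to\infty$.

Corollary 2.5 then shows that $(g-\chi\circ m)\Pi\in C_L^*(X;C_0(M_R))$. So the segment from $g$ to $\chi\circ m$ gives a homotopy in the unitization of this ideal from the unitary in (5.2) to $\exp(2\pi i(\chi\circ m)\Pi)$. The latter represents $\varphi_*\kappa[\Pi_L]$. ∎

*Proof of Theorem 2.6.* Let $y\in KK(C_0(M_R),D)$ satisfy $\alpha(y)=0$. By Bott periodicity we can write
$$\varphi^*y=(Sy')\otimes b,$$
where $y'\in KK(C_0(M_R[L^s]),SD)$, $Sy'$ is its suspension, and $b\in KK(S^2D,D)$ is the Bott equivalence. Lemmas 2.2 and 5.2 give
$$0=\partial\alpha(y)=\partial[\Pi]\otimes y=\kappa[\Pi_L]\otimes\varphi^*y=\kappa(\alpha_L(y'))\otimes b.$$
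Hence $\alpha_L(y')=0$, and $y'=0$ in $E_L(SD)$ by Theorem 4.2. After increasing $R$ and $s$, we have $\varphi^*y=0$. By Lemma 5.1, $y$ is the sum of the images of classes $y_0\in E_{I_0}(D)$ and $y_1\in E_{I_1}(D)$.

The pair $(\alpha_{I_0}y_0,\alpha_{I_1}y_1)$ maps to $\alpha(y)=0$ in (5.1). So there is $w\in K_0(C_L^*(X;D))$ whose images are $\alpha_{I_0}y_0$ and $-\alpha_{I_1}y_1$. Apply the Bott maps. By Theorem 4.2, $y_0$ is the image of $\beta_L(w)$ and $y_1$ is the image of $-\beta_L(w)$. Their images in $E_{[0,\infty)}(D)$ cancel, so $y=0$. ∎

## 6. The $\ell^p$ coarse Novikov conjecture

Fix $1<p<\infty$, with conjugate exponent $p'$. The algebra $B^p(X)$ is the norm closure of the bounded operators on $\ell^p(X;\ell^p)$ which have finite propagation and compact matrix entries. An injective coarse map induces a homomorphism of these algebras by extension by zero. The only property we use of the assembly map
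$$\mu_p:\lim_{d\to\infty}K_*(P_d(X))\to K_*(B^p(X))$$
of [5, 23] is its naturality for such maps.

### 6.1. The space and the class

Let $\mathsf S$ be a finite symmetric generating set of $SL_3(\mathbb Z)$, with word length $|\cdot|$. Let $G_t=SL_3(\mathbb Z/2^t)$ be the congruence quotients, with $G_0$ trivial. Since $SL_3(\mathbb Z)$ has property (T), their Cayley graphs have a uniform spectral gap.

The matrix $g=\operatorname{diag}(3,3^{-1},1)$ defines an element of each $G_t$. For $k\ne0$, the trace $3^k+3^{-k}+1$ of $g^k$ is not an integer. So for each $n\ge2$ we can choose $a=a_n$ such that
$$\operatorname{tr}g^k\not\equiv\operatorname{tr}\gamma\pmod{2^a}\quad\text{whenever }0<|k|\le n,\ \gamma\in SL_3(\mathbb Z),\ |\gamma|\le n.\tag{6.1}$$
Put $b=a+n$. Let $l_s=2^n$ for $0\le s\le b$, and $l_s=2^{n+b-s}$ for $b\le s\le b+n$. We allow loops and multiple edges in the graphs below.

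The graph $\Sigma_n$ has vertices $(s,i)$ with $0\le s\le b+n$ and $0\le i<l_s$. We call $s$ the level. Horizontal edges join $(s,i)$ to $(s,i+1\bmod l_s)$. Vertical edges join $(s,i)$ to $(s+1,i)$ if $s<b$, and to $(s+1,\lfloor i/2\rfloor)$ if $b\le s<b+n$. Let $C_n$ be the circle at level zero.

The graph $X_n$ has a fibre $G_{\min\{s,b\}}$ over each vertex $(s,i)$ of $\Sigma_n$. Its edges are:

1. fibre edges from $(s,i,h)$ to $(s,i,h\gamma)$, for $\gamma\in\mathsf S$;
2. horizontal edges from $(s,i,h)$ to $(s,i+1,h)$, for $i<l_s-1$;
3. *cut edges* from $(s,l_s-1,h)$ to $(s,0,gh)$;
4. over each vertical edge of $\Sigma_n$, an edge from each element of the fibre at level $s+1$ to its reduction in the fibre at level $s$.

The tower of fibres is a discrete form of a warped cone over a profinite completion [17]. The kernel of $G_{t+1}\to G_t$ has at most $2^9$ elements, so the degrees are uniformly bounded. The fibres at level zero are points, so $C_n$ is also a subgraph of $X_n$.

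Let $C$, $\Sigma$ and $X$ be the coarse disjoint unions of these graphs, with distinct components at distance greater than two. The fundamental classes of the circles define
$$[C]=([C_n])_n\in\prod_nK_1(P_1(C_n))=K_1(P_1(C)).$$

**Lemma 6.1.** *The image of $[C]$ is zero in $K_1(P_2(\Sigma))$ and has infinite order in $\lim_dK_1(P_d(X))$.*

*Proof.* A horizontal edge of $\Sigma_n$ and its image at the next level span a simplex of $P_2(\Sigma_n)$. The last level is a single vertex. So $C_n$ is null-homotopic in $P_2(\Sigma_n)$, which proves the first assertion.

For an edge path in $X_n$, let $\theta$ be its signed number of cut edges. We claim that $\theta$ vanishes on every closed path of length at most $n$.

If the path meets a level $s\le a$, it stays at levels at most $b$. Then $\theta$ is the winding number of its projection to a circle of length $2^n>n$, so $\theta=0$.

Otherwise we can reduce all fibre coordinates to $G_a$. Fibre edges multiply on the right by generators, cut edges multiply on the left by $g^{\pm1}$, and the other edges change nothing. Thus $g^\theta h\gamma=h$ in $G_a$, where $|\theta|\le n$ and $|\gamma|\le n$. So $g^\theta$ is conjugate to $\gamma^{-1}$ in $G_a$, and (6.1) forces $\theta=0$.

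When $3d\le n$, the values of $\theta$ on geodesics therefore define an integral 1-cocycle on $P_d(X_n)$. It takes the value one on $C_n$. The corresponding map $P_d(X_n)\to S^1$ has degree one on $C_n$, so $[C_n]$ has infinite order in $K_1(P_d(X_n))$. For fixed $d$ and large $n$, the complex $P_d(X_n)$ is a component of $P_d(X)$. This proves the second assertion. ∎

### 6.2. Vanishing of the index

For $v\in\Sigma$, let $\nu_v$ be the uniform probability measure on the fibre over $v$. Using the Mazur maps $\nu\mapsto\nu^{1/p}$ and $\nu\mapsto\nu^{1/p'}$, define
$$W:\ell^p(\Sigma;\ell^p)\to\ell^p(X;\ell^p),\qquad(Wf)(x)=\sum_v\nu_v(x)^{1/p}f(v),$$
$$W':\ell^p(X;\ell^p)\to\ell^p(\Sigma;\ell^p),\qquad(W'f)(v)=\sum_x\nu_v(x)^{1/p'}f(x).$$
Both operators are contractions. We have $W'W=1$, and $E=WW'$ averages over each fibre.

**Lemma 6.2.** *The formula $\iota(T)=WTW'$ defines a contractive homomorphism $\iota:B^p(\Sigma)\to B^p(X)$.*

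*Proof.* Only the claim about the range needs proof. Let $\mathsf A$ be the Markov operator of the lazy random walk along fibre edges. There is $\lambda<1$ such that $\|\mathsf A^k-E\|\le\lambda^k$ on $\ell^2(X)$. On $\ell^1(X)$ and $\ell^\infty(X)$ the norm is at most two. By the Riesz–Thorin theorem, $\mathsf A^k\to E$ in norm on $\ell^p(X)$, and hence on $\ell^p(X;\ell^p)$; compare [5]. In particular, $EB^p(X)E\subseteq B^p(X)$.

Let $T\in B^p(\Sigma)$ have propagation at most $r$. The edges of $X_n$ over an edge $vw$ of $\Sigma_n$ carry a coupling of $\nu_v$ and $\nu_w$. If $v,w\in\Sigma_n$ and $d(v,w)\le r$, composing these along a path gives a coupling $\tau_{vw}$ supported on pairs at distance at most $r$. For the finitely many pairs $v,w$ in different components with $d(v,w)\le r$, use the product coupling. For $x$ over $v$ and $y$ over $w$, put
$$\widetilde T(x,y)=\frac{\tau_{vw}(x,y)}{\nu_v(x)^{1/p'}\nu_w(y)^{1/p}}\,T(v,w)$$
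if $d(v,w)\le r$, and $\widetilde T(x,y)=0$ otherwise.

The scalar factor is at most one, since $\tau_{vw}(x,y)\le\min\{\nu_v(x),\nu_w(y)\}$. So $\widetilde T$ has finite propagation and uniformly bounded compact entries, and belongs to $B^p(X)$. Each coupling has mass one, which gives $W'\widetilde TW=T$. Therefore $\iota(T)=E\widetilde TE\in B^p(X)$. The general case follows by continuity. ∎

**Theorem 6.3.** *The image of $[C]$ in $\lim_dK_1(P_d(X))$ has infinite order and lies in the kernel of $\mu_p$ for every $1<p<\infty$.*

*Proof.* Let $j_X:C\to X$ and $j_\Sigma:C\to\Sigma$ be the inclusions. The fibres over $C$ are points, so $B^p(C)\to B^p(X)$ is the composition of $B^p(C)\to B^p(\Sigma)$ with $\iota$. Naturality and Lemma 6.1 give
$$\mu_p\big((j_X)_*[C]\big)=(j_X)_*\mu_p[C]=\iota_*(j_\Sigma)_*\mu_p[C]=\iota_*\mu_p\big((j_\Sigma)_*[C]\big)=0.$$
The class has infinite order by Lemma 6.1. Neither $X$ nor $[C]$ depends on $p$. ∎

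**Remark 6.4.** We do not determine whether $\alpha$ is always surjective, or whether $\ker\mu_p$ is independent of $p\in(1,\infty)$ for every space with bounded geometry.
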